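\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\newtheorem{intromaintheorem}[introtheorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{subsec}[theorem]{}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\UPic}{UPic}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spin}{Spin}
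\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\sgn}{sgn}

\title[Homotopy classes and homogeneous spaces]
{Homotopy classes and rational points\\ of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a homogeneous space of a connected linear algebraic group, with connected stabilizers. Over a $p$-adic field, a number field or the function field of a complex surface, the elementary obstruction and the real points decide whether $X$ has a rational point.

We prove that over $\Q(t_1,t_2,t_3)$, over $\R(t_1,t_2,t_3)$, and over every real function field in at least three variables, no algorithm decides this question. This holds for a fixed split simply connected group and a fixed simply connected stabilizer, so that the extended Picard complex is zero. Over the first two fields it holds among spaces having a zero-cycle of degree one and points over all henselizations and real closures.

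The result follows from a universality theorem: every extension problem for maps of finite simplicial complexes is equivalent to the existence of a rational point on such a homogeneous space over some field $\Q(t_1,\dots,t_n)$.
\end{abstract}

\maketitle

\section*{Introduction}

All fields are of characteristic $0$, and all algebraic groups are linear. A field is \emph{real} if it has an ordering. A bar denotes base change to an algebraic closure. We write $k((t_1,\dots,t_n))$ for the fraction field of $k[[t_1,\dots,t_n]]$. Simplicial complexes are finite and are identified with their realizations.

Let $X$ be a homogeneous space of a connected $F$-group $G$ with $\Pic(\ov G)=0$, and let $\ov H$ be a geometric stabilizer. Borovoi and van Hamel \cite{BvH} expressed the extended Picard complex of $X$ through character groups:
\begin{equation}\label{eq:BvH}
\UPic(\ov X)\cong[\XX(\ov G)\to\XX(\ov H)\rangle .
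\end{equation}
They deduced a formula for the elementary obstruction $e(X)$, which lies in the group $\operatorname{Ext}^1(\UPic(\ov X),\ov F{}^\times)$.

Suppose that $\ov H$ is connected. Then $e(X)=0$ implies $X(F)\neq\emptyset$ if $F$ is $p$-adic, if $F$ is a number field and $X$ has points at the real places, or if $F$ is the function field of a complex surface; see \cite{BCTS} and, for factors of type $E_8$ in the last case, \cite{dJHS}. Complete criteria are also known over function fields of real curves \cite{Sch}, and over finite extensions of $\C((x,y))$ and $\C((t))(x)$ \cite{ILA,GL}.

One may hope to treat fields of larger dimension by adding local conditions and cohomological invariants of higher degree. We show that this is impossible. Even when the complex \eqref{eq:BvH} is zero, the existence of a rational point can encode an arbitrary extension problem of homotopy theory.

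An \emph{extension problem of size $n$} with target a nonempty simplicial complex $Y$ consists of a triangulation, with rational vertices, of an $(n-1)$-simplex $D$, two subcomplexes $Q\subset P\subset D$, and a simplicial map $f_0\colon Q\to Y$. Every simplicial pair $(P,Q)$ with at most $n$ vertices occurs in this way.

\begin{intromaintheorem}[Theorem \ref{th:main}]\label{in:main}
Let $n\ge2$, let $K=\Q(t_1,\dots,t_n)$, and let $Y$ be a nonempty simplicial complex. There exist a split spinor group $G$, an integer $m$, and a smooth morphism of $\Q$-varieties $\sX\to B$, whose fibres are homogeneous spaces of $G$ with geometric stabilizer $\SL_2^m$, with the following property. From any extension problem $(P,Q,f_0)$ of size $n$ with target $Y$ one can compute a point $a\in B(K)$ such that, for the fibre $X=\sX_a$, the following are equivalent:
\begin{enumerate}
\item[(i)] $X(K)\ne\emptyset$;
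\item[(ii)] $X$ has a point over $k((t_1,\dots,t_n))$ for some real field $k$;
\item[(iii)] $f_0$ extends to a continuous map $P\to Y$.
\end{enumerate}
\end{intromaintheorem}

Since $G$ and $\SL_2^m$ are semisimple and simply connected, \eqref{eq:BvH} gives $\UPic(\ov X)=0$, and hence $e(X)=0$, for all these spaces. We describe three applications.

\bigskip
\noindent\textbf{Local points and zero-cycles.}
Call the problem \emph{spherical} if $P=D$ and $Q=\partial D$. Condition (iii) then says that $f_0\colon S^{n-2}\to Y$ is null-homotopic.

\begin{introtheorem}[Theorems \ref{th:local} and \ref{th:cycle}]\label{in:local}
Let $X$ be attached to a spherical problem, and let $k=\Q$ or $\R$.
\begin{enumerate}
\item[(i)] $X$ has a point over every real closure of $k(t_1,\dots,t_n)$, and over its henselization at every nontrivial valuation, of any rank.
\item[(ii)] If $n=3$, $Y$ is connected and $H_1(Y,\Z)=0$, then $X$ has a zero-cycle of degree one.
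\end{enumerate}
\end{introtheorem}

For example, the Hopf map $S^3\to S^2$ gives a counterexample to the Hasse principle over $\R(t_1,\dots,t_5)$. The identity map of $S^0$ gives one over $\R(t_1,t_2)$. Thus the criterion valid over number fields already fails for this field, which has the same virtual cohomological dimension.

\bigskip
\noindent\textbf{Undecidability.}

\begin{introtheorem}[Theorem \ref{th:undec}]\label{in:undec}
Let $K=\Q(t_1,t_2,t_3)$. There is a computable sequence of $K$-fibres $X_1,X_2,\dots$ of a single family $\sX\to B$ as above, all satisfying the conclusions of Theorem \ref{in:local}, such that the set
\[
\{\nu : X_\nu(K)=\emptyset\}
\]
is not recursively enumerable. If $F$ is a real field, finitely generated of transcendence degree at least $3$ over some subfield, then for a suitable embedding $K\subset F$ this set equals $\{\nu : X_\nu(F)=\emptyset\}$.
\end{introtheorem}

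Hence, over such a field, no obstruction whose nonvanishing can be certified by a finite computation accounts for all homogeneous spaces with connected stabilizers and no rational point.

\bigskip
\noindent\textbf{$R$-equivalence.}
A torus over a finitely generated field has finitely many $R$-equivalence classes \cite{CTS}. Homogeneous spaces with connected stabilizers can have infinitely many, as one sees by taking $\Gamma=\Z$ below.

\begin{introtheorem}[Theorem \ref{th:R}]
Let $\Gamma$ be a finitely presented group and $K=\Q(t_1,t_2,t_3)$. There is a homogeneous space $X$ over $K$, as in Main Theorem \ref{in:main}, such that $X(K)/R$ maps onto the set of conjugacy classes of $\Gamma$.
\end{introtheorem}

\begin{Remarks}
(1) For arbitrary varieties over a real rational function field, undecidability is due to Denef \cite{Den}, whose proof uses elliptic curves. Homogeneous spaces with a zero-cycle of degree one and no rational point were found by Florence \cite{Flo} and Parimala \cite{Par}.

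(2) Our method has several antecedents. Harbater, Hartmann and Krashen \cite{HHK} related local-global principles for torsors to the topology of a reduction graph. G\l adki and Marshall \cite{GM} showed that existential conditions on signs in $\R(x,y)$ need not obey a local-global principle. The orderings in \ref{ss:leading} are the classical ones of Baer and Krull, and the estimate in Lemma \ref{lem:bump} is familiar from Viro's dequantization \cite{Viro}. The step that produces homotopy theory from sign conditions is Lemma \ref{lem:key}.

(3) The proofs need orderings. They leave open the decidability question over $\C(t_1,\dots,t_n)$ for $n\ge3$, and also over $\R(t_1,t_2)$. They say nothing about disconnected stabilizers over number fields.
\end{Remarks}

\section{Preliminaries}

\begin{subsec}\label{ss:small}
We fix $n\ge2$ and put $K=\Q(t_1,\dots,t_n)$. Call a field $F$ \emph{small} if $\cd_2F(\sqrt{-1})\le n+2$. Every algebraic extension of $K$ or of $\R(t_1,\dots,t_n)$ is small \cite[Ch.~II, \S4]{Serre}. We write $d\times\varphi$ for the orthogonal sum of $d$ copies of a quadratic form $\varphi$.
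\end{subsec}

\begin{lemma}[well known]\label{lem:torsion}
Let $\varphi$ be a nondegenerate quadratic form over a small field $F$, of signature $0$ at every ordering. Then $2^{n+3}\times\varphi$ is hyperbolic.
\end{lemma}

\begin{proof}
By Pfister's local-global principle \cite[Ch.~VIII, \S3]{Lam}, the Witt class of $\varphi$ is killed by a power of $2$. It therefore suffices to show that $I^{n+3}F$ has no $2$-torsion. Let $j\ge n+3$. Since $H^j(F(\sqrt{-1}),\Z/2)=0$, the exact sequence of a quadratic extension shows that cup product with $(-1)$ is injective on $H^j(F,\Z/2)$. (If $-1$ is a square, this group is zero.) The graded rings $\bigoplus I^j/I^{j+1}$ and $\bigoplus H^j(F,\Z/2)$ are isomorphic \cite{OVV}, and $2$ corresponds to $(-1)$. So multiplication by $2$ embeds $I^j/I^{j+1}$ in $I^{j+1}/I^{j+2}$. Finally, $\bigcap I^j=0$ by the Arason--Pfister theorem \cite[Ch.~X, \S5]{Lam}.
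\end{proof}

\begin{subsec}\label{ss:leading}
\emph{Leading terms.}
Let $k$ be an ordered field. A vector $w\in\R^n$ is \emph{generic} if its coordinates are linearly independent over $\Q$. A nonzero polynomial then has a unique term $ct^\alpha$ with $\langle\alpha,w\rangle$ minimal. The same holds for a power series if all $w_i>0$. Taking quotients, we get the \emph{leading term} $ct^\alpha$ of a nonzero element $x$ of $k(t_1,\dots,t_n)$, or of $k((t_1,\dots,t_n))$, and a valuation $v_w(x)=\langle\alpha,w\rangle$.

For fixed $x$, only finitely many exponents $\alpha$ occur, and $w\mapsto v_w(x)$ extends continuously to nongeneric $w$. Indeed, this function is a difference of two minima of finitely many linear forms. For power series this holds because a subset of $\Z_{\ge0}^n$ has finitely many minimal elements.

For $\eps\in\{\pm1\}^n$, the rule $\sgn(x)=\sgn(c)\,\eps^\alpha$ defines an ordering $\oo_{w,\eps}$. Elements with $v_w>0$ are infinitesimal for it. We write $\oo_w$ when $\eps=(-1,\dots,-1)$.
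\end{subsec}

\begin{subsec}\label{ss:real}
\emph{Real points.}
For $t\in(\R^\times)^n$ put $\Log t=(-\log|t_1|,\dots,-\log|t_n|)$. For $u\in\R^n$ put $|u|=\max|u_i|$. If $u\ne0$, let $[u]$ be its class in the sphere $\Sph^{n-1}=(\R^n\smallsetminus0)/\R_{>0}$. To nonempty finite sets $A_1,\dots,A_b\subset\Z^n$ we attach
\begin{equation}\label{eq:g}
g=\sum_{\nu=1}^b\Big(\sum_{\alpha\in A_\nu}t^{2\alpha}\Big)^{-1}\in K,
\qquad
\psi(u)=\max_\nu\,\min_{\alpha\in A_\nu}\langle\alpha,u\rangle .
\end{equation}
The function $g$ is regular on $(\R^\times)^n$. For $u=\Log t$ we have
\begin{equation}\label{eq:estimate}
\frac{e^{2\psi(u)}}{\max_\nu\#A_\nu}\ \le\ g(t)\ \le\ b\,e^{2\psi(u)} .
\end{equation}
We also allow $b=0$, with $g=0$.
\end{subsec}

\begin{lemma}\label{lem:bump}
Let $U,V\subset\Sph^{n-1}$ be disjoint compact sets. There is a function $g$ as in \eqref{eq:g} such that, whenever $u=\Log t$ satisfies $|u|\ge1$,
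\[
g(t)>e^{|u|}\ \text{ if }[u]\in U,\qquad g(t)<e^{-|u|}\ \text{ if }[u]\in V .
\]
Moreover, $v_w(g)>0$ for all generic $w$ with $[w]\in V$.
\end{lemma}

\begin{proof}
If $U=\emptyset$, take $g=0$. Otherwise cover $U$ by the interiors of finitely many pointed closed rational polyhedral cones that miss $V$. Write the $\nu$-th cone as $\{u:\langle\alpha,u\rangle\ge0\text{ for all }\alpha\in A_\nu\}$, with $A_\nu\subset\Z^n\smallsetminus0$. By compactness there is $c>0$ such that $\psi(u)\ge c|u|$ over $U$ and $\psi(u)\le-c|u|$ over $V$. Multiplying all the $A_\nu$ by a large integer, we make $c$ as large as we wish without changing $b$ or $\#A_\nu$. Now apply \eqref{eq:estimate}. The last assertion follows from $v_w(g)\ge-2\psi(w)$.
\end{proof}

\section{The homogeneous space of a sign condition}\label{sec:space}

\begin{definition}
A \emph{sign condition} with $\ell$ parameters and $m\ge1$ unknowns is a proper subset $\Omega\subset\{\pm1\}^\ell\times\{\pm1\}^m$. Let $a\in(F^\times)^\ell$. A \emph{solution} over $F$ is an element $x\in(F^\times)^m$ such that $(\sgn a,\sgn x)\in\Omega$ at every ordering of $F$.
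\end{definition}

If $F$ is not real, every $x$ is a solution.

\begin{construction}\label{con:X}
Let $\HH$ be the quaternion algebra $(-1,-1)$ over $\Q$, and let $N=4\times\langle1\rangle$ be its norm form. Put $H=\SL_1(\HH)^m$. Let $B=\mathbf{G}_{\mathrm m}^\ell$, with coordinates $a_1,\dots,a_\ell$. Over $B$ consider the quadratic form
\[
q=\mathop{\perp}_{(\delta,\eps)\notin\Omega}\
\bigotimes_{i=1}^{\ell}\langle1,\delta_ia_i\rangle\otimes\bigotimes_{j=1}^m(N\perp\eps_jN).
\]
In each summand, let the $j$-th factor of $H$ act on the space $\HH\oplus\HH$ of $N\perp\eps_jN$, by left multiplication on the second copy of $\HH$. This embeds $H_B$ in $\operatorname{SO}(q)$. As $H$ is simply connected, the embedding lifts to $\Spin(q)$.

We have $q=4\times\langle c_1,\dots,c_M\rangle$, where $M$ is even and each $c_\nu$ is a monomial in the $a_i$ up to sign. Let $h=4\times\langle-1,1,\dots,-1,1\rangle$ be the hyperbolic form of the same dimension, and put $G=\Spin(h)$. Let $z_\nu\in G(\Q)$ be the Clifford product of the four basis vectors in the $\nu$-th block of $h$. It acts by $-1$ on that block and trivially on the others. The $z_\nu$ commute and have square $1$, so they define a homomorphism $\mu_2^M\to G$.

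Let $E\to B$ be the right $G$-torsor induced by the $\mu_2^M$-torsor of square roots of the $(-1)^\nu c_\nu$. The twist of $h$ by $E$ is $q$, so the automorphism group of $E$ is $\Spin(q)$. Thus the reductive group $H$ acts freely on the left on the affine variety $E$. We set
\[
\sX=H\backslash E .
\]
Then $E\to\sX$ is an $H$-torsor and $\sX\to B$ is smooth. Each fibre $\sX_a$ is a right homogeneous space of $G$ with geometric stabilizer $\ov H\cong\SL_2^m$.
\end{construction}

\begin{subsec}\label{ss:class}
Recall that $H^1(F,H)=(F^\times/\Nrd\HH_F^\times)^m$, where $x$ corresponds to the right torsor $T_x=\{z\in\HH^m:\Nrd z_j=x_j\}$; see \cite[\S29]{KMRT}. The fibre of $E\to\sX$ over an $F$-point $\xi$, made into a right torsor, is some $T_x$. We call $x$ a \emph{class} of $\xi$. Reduced norms are sums of squares, so the signs of the $x_j$ depend only on $\xi$.
\end{subsec}

\begin{proposition}\label{prop:X}
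Let $a\in B(F)$.
\begin{enumerate}
\item[(i)] Any class of a point of $\sX_a(F)$ is a solution of $\Omega$.
\item[(ii)] If $F$ is small and $2m\ge n+3$, then every solution is a class of a point of $\sX_a(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The element $x$ is a class of an $F$-point if and only if the $G$-torsor $T_x\times^HE_a$ is trivial. The determinant and the spinor norm of the hyperbolic form $h$ are surjective. Hence $H^1(F,G)\to H^1(F,\operatorname{O}(h))$ has trivial kernel. So our torsor is trivial if and only if the twist $q_x$ of $q$ by $T_x$ is hyperbolic.

Twisting replaces $\eps_jN$ by $\eps_jx_jN$. Therefore
\[
q_x\cong4^m\times\varphi,\qquad
\varphi=\mathop{\perp}_{(\delta,\eps)\notin\Omega}\
\bigotimes_i\langle1,\delta_ia_i\rangle\otimes\bigotimes_j\langle1,\eps_jx_j\rangle .
\]
At any ordering, the signature of $\varphi$ is $0$ if $(\sgn a,\sgn x)\in\Omega$, and $2^{\ell+m}$ otherwise. This gives (i), and (ii) follows from Lemma \ref{lem:torsion}.
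\end{proof}

\section{The sign condition of an extension problem}\label{sec:sign}

\begin{subsec}\label{ss:thick}
Let $(P,Q,f_0)$ be an extension problem of size $n$ with target $Y$. By a rational affine map we place $D$ in $\{u\in\R_{>0}^n:\sum u_i=1\}$. We also regard $D$ as a subset of $\Sph^{n-1}$.

Let $\beta_p\colon D\to[0,1]$ be the barycentric coordinate of a vertex $p$ of the triangulation. At every point some $\beta_p$ is at least $1/n$. We may therefore define a continuous map $\rho\colon D\to D$ by requiring the coordinates of $\rho(z)$ to be proportional to $\max(\beta_p(z)-\frac1{2n},0)$. It maps each simplex to itself.

For a subcomplex $A$, the set $\rho^{-1}(A)$ contains $A$. It is the union of the $(n-1)$-dimensional rational polytopes
\begin{equation}\label{eq:polytope}
\{z\in\tau:\ \beta_p(z)\le\tfrac1{2n}\text{ for all }p\notin\tau'\},
\end{equation}
where $\tau$ is an $(n-1)$-simplex of the triangulation and $\tau'$ is a nonempty face of $\tau$ lying in $A$.

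Let $\Lambda$ consist of the closed simplices $\sigma$ of $Y$ and one further symbol $*$. Put
\[
C_\sigma=\rho^{-1}(f_0^{-1}(\sigma)),\quad Y_\sigma=\sigma,\qquad
C_*=\rho^{-1}(P),\quad Y_*=Y .
\]
A continuous map $f$ from a subset of $D$ to $Y$ is \emph{admissible} if, for every $\lambda\in\Lambda$, it sends the points of its domain that lie in $C_\lambda$ into $Y_\lambda$.
\end{subsec}

\begin{lemma}\label{lem:admissible}
The map $f_0$ extends to $P$ if and only if there is an admissible map $C_*\to Y$.
\end{lemma}

\begin{proof}
If $f$ extends $f_0$, then $f\circ\rho$ is admissible. Conversely, let $f$ be admissible. For $z\in Q$, the point $f(z)$ lies in the smallest simplex containing $f_0(z)$. So $f|_Q$ is linearly homotopic to $f_0$, and the homotopy extension property of $(P,Q)$ applies.
\end{proof}

\begin{subsec}\label{ss:markers}
\emph{The parameters.}
Fix $\lambda\in\Lambda$, and let $b$ be the number of polytopes \eqref{eq:polytope} making up $C_\lambda$. Define the cone over the $\nu$-th polytope by inequalities $\langle\alpha,u\rangle\ge0$, with $\alpha$ in a finite set $A_\nu\subset\Z^n\smallsetminus0$. With $g$ as in \eqref{eq:g}, put
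\[
a_\lambda=b+1-g\in K .
\]
This element is nonzero, being positive at $(1,\dots,1)$. It has two properties:
\begin{enumerate}
\item[(A1)] if $t\in(\R^\times)^n$ and $a_\lambda(t)<0$, then $\Log t\ne0$ and $[\Log t]\in C_\lambda$;
\item[(A2)] if $w\in C_\lambda$ is generic, then $a_\lambda<0$ at $\oo_w$.
\end{enumerate}
In case (A1), the estimate \eqref{eq:estimate} gives $\psi(\Log t)>0$. In case (A2), there is a $\nu$ with $\langle\alpha,w\rangle>0$ for all $\alpha\in A_\nu$, so $g$ is positive and infinitely large at $\oo_w$.
\end{subsec}

\begin{definition}\label{def:Omega}
The sign condition $\Omega_Y$ has parameters $t_1,\dots,t_n$ and $a_\lambda$ $(\lambda\in\Lambda)$. Its unknowns are $y$ and the $x_{j,i}$, where $j$ is a vertex of $Y$ and $1\le i\le n$. It consists of the following requirements.
\begin{enumerate}
\item[(S1)] For each $i$: if $t_i>0$, then $y>0$ and $x_{j,i}>0$ for all $j$.
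\item[(S2)] For each $\lambda$: if all $t_i<0$, $y>0$ and $a_\lambda<0$, then
\begin{enumerate}
\item[(a)] for some $j$, all of $x_{j,1},\dots,x_{j,n}$ are negative;
\item[(b)] the vertices $j$ for which some $x_{j,i}$ is negative span a simplex of $Y_\lambda$.
\end{enumerate}
\end{enumerate}
\end{definition}

This condition depends only on $n$ and $Y$. It has $m\ge n+1$ unknowns, so $2m\ge n+3$. Let $\sX\to B$ be its family from Construction \ref{con:X}. The homogeneous space \emph{attached} to the extension problem is the fibre $X$ over the $K$-point $a=((t_i),(a_\lambda))$. The formulas above compute $a$ from $(P,Q,f_0)$.

\section{From solutions to continuous maps}\label{sec:necessity}

In this section $k$ is an ordered field, and $(x,y)$ is a solution of $\Omega_Y$ over $k((t_1,\dots,t_n))$. Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$.

\begin{lemma}\label{lem:parity}
Let $w\in D$ be generic. Then $y>0$ at $\oo_w$. The leading exponent of $x_{j,i}$ is congruent modulo $2$ to $e_i$ if $x_{j,i}<0$ at $\oo_w$, and to $0$ otherwise.
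\end{lemma}

\begin{proof}
Let $ct^\alpha$ be the leading term of $x_{j,i}$. By (S1), we have $\sgn(c)\eps^\alpha=1$ for all $\eps$ with $\eps_i=1$. Hence $c>0$, and all coordinates of $\alpha$ except possibly $\alpha_i$ are even. The sign at $\oo_w$ is then $(-1)^{\alpha_i}$. The same argument applies to $y$, both with $i=1$ and with $i=2$. So $y$ has a positive leading coefficient and an even leading exponent.
\end{proof}

\begin{definition}
For a vertex $j$ of $Y$, let $U_j$ (resp.\ $V_j$) be the closure in $D$ of the set of generic $w$ such that $x_{j,1},\dots,x_{j,n}$ are all negative (resp.\ all positive) at $\oo_w$.
\end{definition}

The sign of each $x_{j,i}$ may jump as $w$ moves. The next lemma says that all $n$ of them cannot jump at the same point.

\begin{lemma}\label{lem:key}
We have $U_j\cap V_j=\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $w$ lies in both sets. Approach $w$ by generic points of each kind. By \ref{ss:leading} we may assume that the leading exponents of the $x_{j,i}$ are constant along each of the two sequences. Call them $\alpha^{(i)}$ and $\gamma^{(i)}$, respectively. The continuity of $w\mapsto v_w(x_{j,i})$ gives
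\[
\langle\alpha^{(i)}-\gamma^{(i)},w\rangle=0\qquad(1\le i\le n).
\]
By Lemma \ref{lem:parity}, the matrix of this system is congruent to the identity modulo $2$. Its determinant is odd, so $w=0$. This contradicts $w\in D$.
\end{proof}

\begin{proposition}\label{prop:necessity}
Let $\phi_j(z)$ be the distance from $z$ to $V_j$, or $1$ if $V_j=\emptyset$. Then the functions $\phi_j/\sum_{j'}\phi_{j'}$ are the barycentric coordinates of an admissible map $f_x\colon C_*\to Y$.
\end{proposition}

\begin{proof}
Let $z\in C_\lambda$. Since $C_\lambda$ is a union of polytopes of full dimension, $z$ is a limit of generic points $w_\nu\in C_\lambda$. By (A2) and Lemma \ref{lem:parity}, the hypotheses of (S2) hold at each $\oo_{w_\nu}$.

By (a), after passing to a subsequence, all $w_\nu$ lie in one set $U_j$. Then $z\in U_j$, and $\phi_j(z)>0$ by Lemma \ref{lem:key}. So the denominator does not vanish on $C_*$.

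Let $J=\{j:z\notin V_j\}$. For large $\nu$ we have $w_\nu\notin V_j$ for all $j\in J$. Thus for each $j\in J$ some $x_{j,i}$ is negative at $\oo_{w_\nu}$. By (b), the set $J$ spans a simplex of $Y_\lambda$. This simplex contains $f_x(z)$.
\end{proof}

\section{From continuous maps to solutions}\label{sec:sufficiency}

When we test (S1) and (S2) at a real point, we count the value $0$ as positive. For later use we allow extra variables. Let $n'\ge n$, and let $\pi\colon\R^{n'}\to\R^n$ be the projection to the first $n$ coordinates.

\begin{proposition}\label{prop:sufficiency}
Let $Z\subset\Sph^{n'-1}$ be compact, and let $R\ge1$. Let $f\colon Z\to Y$ be a continuous map such that $f([u])\in Y_\lambda$ whenever $\pi(u)\ne0$ and $[\pi(u)]\in C_\lambda$. Then there are nonzero functions $x_{j,i}\in\Q(t_1,\dots,t_{n'})$ and $y\in K$, regular on $(\R^\times)^{n'}$, with the following properties:
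\begin{enumerate}
\item[(i)] \textup{(S1)} holds at every $t\in(\R^\times)^{n'}$;
\item[(ii)] \textup{(S2)} holds at $t$ if $|\Log t|\le R$ or $[\Log t]\in Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ have $d$ vertices, and let $f_j$ be the barycentric coordinates of $f$. Apply Lemma \ref{lem:bump}, in $n'$ variables, to the subsets
\[
U=\{f_j\ge1/d\},\qquad V=\{f_j\le1/(2d)\}
\]
of $Z$. Call the resulting function $g_j$, and put
\[
x_{j,i}=1+t_ig_j,\qquad y=\sum_{i=1}^n(1+t_i/c)^{2r}-1 .
\]
Here $c>e^R$ is an integer, and $r$ is so large that $y<0$ on the cube $[-e^R,-e^{-R}]^n$. Since $g_j\ge0$, condition (S1) holds everywhere. In particular, all these functions are nonzero.

Let $t$ be a point as in (ii) that satisfies the hypotheses of (S2) for some $\lambda$, and put $u=\Log t$. Since $y(t)\ge0$, we have $|u|>R$. Hence $z=[u]$ lies in $Z$, and $f(z)\in Y_\lambda$ by (A1). Note that $e^{-|u|}\le-t_i\le e^{|u|}$ for $i\le n$.

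For some $j$ we have $f_j(z)\ge1/d$. Then $g_j(t)>e^{|u|}$, so all $x_{j,i}(t)$ are negative. This proves (a). If $f_j(z)=0$, then $g_j(t)<e^{-|u|}$, so all $x_{j,i}(t)$ are positive. Thus the vertices in (b) belong to the smallest simplex containing $f(z)$, which lies in $Y_\lambda$.
\end{proof}

We now prove Main Theorem \ref{in:main}.

\begin{theorem}\label{th:main}
Let $X$ be attached to the extension problem $(P,Q,f_0)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $X(K)\ne\emptyset$;
\item[(ii)] $X$ has a point over $k((t_1,\dots,t_n))$ for some real field $k$;
\item[(iii)] $f_0$ extends to a continuous map $P\to Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). Assume (ii). Proposition \ref{prop:X}(i) gives a solution, Proposition \ref{prop:necessity} gives an admissible map, and Lemma \ref{lem:admissible} gives (iii).

Assume (iii). Apply Proposition \ref{prop:sufficiency} to an admissible map, with $n'=n$, $Z=C_*$ and $R=1$. By (A1), the hypotheses of (S2) can hold only where $[\Log t]\in Z$. So (S1) and (S2) hold at all points of $(\R^\times)^n$. By Tarski's transfer principle, they hold at all points with nonzero coordinates in any real closed field. Taking the point $(t_1,\dots,t_n)$ in each real closure of $K$, we see that $(x,y)$ is a solution over $K$. Proposition \ref{prop:X}(ii) now gives (i).
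\end{proof}

\section{Local points and zero-cycles}

In this section $X$ is attached to a spherical problem, so that $C_*=D$.

\begin{lemma}\label{lem:puncture}
There is a nonempty open set $O$ in the interior of $D$, disjoint from all the $C_\sigma$, such that for every $z_0\in O$ there is an admissible map $D\smallsetminus\{z_0\}\to Y$.
\end{lemma}

\begin{proof}
Let $O$ be the preimage under $\rho$ of the interior of an $(n-1)$-simplex of the triangulation. Then $\rho$ maps $O$ bijectively onto that interior. So $\rho$ maps $D\smallsetminus\{z_0\}$ into $D\smallsetminus\{\rho(z_0)\}$. Compose $\rho$ with a retraction of the latter set onto $\partial D$, and then with $f_0$.
\end{proof}

\begin{theorem}\label{th:local}
Let $F=k(t_1,\dots,t_n)$, where $k=\Q$ or $\R$. Let $L$ be a real closure of $F$, or its henselization at a nontrivial valuation $v$. Then $X(L)\ne\emptyset$.
\end{theorem}

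\begin{proof}
The field $L$ is small, so it suffices to find a solution over $L$. If $L$ is real closed, take all $x_{j,i}=1$; take $y=-1$ if all $t_i<0$, and $y=1$ otherwise.

Let $L$ be a henselization. We may assume that it is real. A henselian valuation ring is convex for every ordering \cite[\S4.3]{EP}. The unique ordering of $k$ is archimedean, so $v$ is trivial on $k$. Hence $v$ has finite rank, and it has a coarsening $v_1$ of rank one. Choose a generic $w\in O$ such that $v_w$ is not equivalent to $v_1$. By the approximation theorem there are nonzero $p,p'\in k[t_1,\dots,t_n]$ with
\[
v_1(p/p')>0>v_w(p/p') .
\]
The first inequality gives $p^2<p'^2$ at every ordering of $L$.

For $[\Log t]$ near $w$ and $|\Log t|$ large, the values $p(t)$ and $p'(t)$ are dominated by the leading terms at $w$. So the second inequality gives an open neighbourhood $W$ of $w$ and a number $R\ge1$ such that
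\[
p(t)^2>p'(t)^2\quad\text{if }[\Log t]\in W\text{ and }|\Log t|>R .
\]
Apply Proposition \ref{prop:sufficiency} with this $R$, with $Z=D\smallsetminus W$, and with the map of Lemma \ref{lem:puncture} for $z_0=w$. In view of (A1), conditions (S1) and (S2) hold at every $t\in(\R^\times)^n$ with $p(t)^2\le p'(t)^2$. By Tarski's principle, $(x,y)$ is a solution over $L$.
\end{proof}

\begin{theorem}\label{th:cycle}
Suppose that $n=3$, that $Y$ is connected, and that $H_1(Y,\Z)=0$. Then $X$ has a zero-cycle of degree one.
\end{theorem}

The field $K(\sqrt{-1})$ is small and has no orderings, so $X$ has a point over it. We construct a point of odd degree in three steps.

\begin{subsec}
\emph{A surface.}
Choose a closed disc $\Delta\subset O$. Let $f_1$ be the map of Lemma \ref{lem:puncture} for an interior point $z_0$ of $\Delta$. The loop $f_1|_{\partial\Delta}$ is a product of commutators. It therefore extends to a compact connected orientable surface $\Sigma$ with boundary $\partial\Delta$.

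Take $n'=4$ and write $s=t_4$. Identify the complement of the two poles $[(0,0,0,\pm1)]$ in $\Sph^3$ with $\Sph^2\times\R$, so that $\pi$ becomes the first projection. Realize $\Sigma$ as $\Delta\times0$ with disjoint handles attached over the interior $\Delta^\circ$. Together with $(\Sph^2\smallsetminus\Delta)\times0$, it forms a closed surface separating the poles.

Let $W$ be a thin closed tubular neighbourhood of this surface, which over $\Sph^2\smallsetminus\Delta^\circ$ is the product with an interval. The complement of the interior of $W$ is a disjoint union of compact neighbourhoods $U$ of $[(0,0,0,-1)]$ and $V$ of $[(0,0,0,1)]$.

Put $Z=W\cap(D\times\R)$. Define $f\colon Z\to Y$ as $f_1\circ\pi$ over $D\smallsetminus\Delta^\circ$, and as the projection to $\Sigma$ followed by $\Sigma\to Y$ over $\Delta$. Since $\Delta$ meets no $C_\sigma$, Proposition \ref{prop:sufficiency} applies to $f$ with $R=1$. It gives functions $x_{j,i}\in K(s)$ and $y\in K$.
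\end{subsec}

\begin{subsec}
\emph{An extension of odd degree.}
Let $g\in K(s)$ be given by Lemma \ref{lem:bump} for $U$ and $V$. Write $g=p'/p$, where $p$ and $p'$ are nonempty sums of squares of Laurent monomials. Their highest and lowest exponents in $s$ are even, and do not change when $t_1,t_2,t_3$ are specialized to nonzero real numbers.

After such a specialization, $|sg|>1$ for large $|s|$, and $|sg|<1$ for small $|s|$. Hence the highest term of $p+sp'$ in $s$ comes from $sp'$, and the lowest comes from $p$. These terms have exponents of opposite parity. So $p+sp'$ has a nonzero root $\theta$ in an extension $L/K$ of odd degree.
\end{subsec}

\begin{subsec}
\emph{A solution over $L$.}
We may assume that $L$ is real. Then every function \eqref{eq:g} is defined at $s=\theta$, and $1+\theta g(\theta)=0$.

Consider a point $(t,s)\in(\R^\times)^4$ with $1+sg=0$, and put $u=\Log(t,s)$. Since $|sg|=1$, either $|u|<1$ or $[u]\in W$. In the second case, if some $a_\lambda(t)$ is negative, then $[u]\in Z$ by (A1). Thus (S1) and (S2) hold at every such point.

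By Tarski's principle, the elements $x_{j,i}(\theta)$ and $y$ satisfy (S1) and (S2) at every ordering of $L$. Replacing by $1$ any of them that vanishes, we obtain a solution over $L$. So $X(L)\ne\emptyset$ by Proposition \ref{prop:X}(ii), and Theorem \ref{th:cycle} is proved.\qed
\end{subsec}

\section{Undecidability}

\begin{lemma}[well known]\label{lem:group}
There is a finitely presented perfect group with unsolvable word problem.
\end{lemma}

\begin{proof}
By the Novikov--Boone theorem \cite[Ch.~12]{Rot}, some finitely presented group has unsolvable word problem. Its free product with $\Z$ is generated by finitely many elements of infinite order. For each of them, amalgamate a copy of $A_5*A_5$ along the infinite cyclic group that it generates. The resulting group is finitely presented, contains the original group, and is generated by perfect subgroups.
\end{proof}

\begin{lemma}[well known]\label{lem:embedding}
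Let $F$ be a real field, finitely generated of transcendence degree at least $3$ over a subfield. Then there are a real field $k$ and embeddings
\[
\Q(t_1,t_2,t_3)\subset F\subset k((t_1,t_2,t_3))
\]
whose composite is the natural one.
\end{lemma}

\begin{proof}
Enlarging the subfield, we may assume that $F$ is the function field of a smooth affine threefold. By the Artin--Lang theorem, this threefold has a closed point with real residue field $k$. Let $t_1,t_2,t_3$ be regular parameters at that point. The completed local ring is $k[[t_1,t_2,t_3]]$.
\end{proof}

\begin{theorem}\label{th:undec}
Let $n=3$, and let $Y$ be a connected simplicial complex whose fundamental group is as in Lemma \ref{lem:group}. Let $X_1,X_2,\dots$ be attached to an effective enumeration of the spherical problems with target $Y$. Then Theorems \ref{th:local} and \ref{th:cycle} apply to every $X_\nu$. For $K\subset F$ as in Lemma \ref{lem:embedding}, the set $\{\nu:X_\nu(F)=\emptyset\}$ does not depend on $F$ and is not recursively enumerable.
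\end{theorem}

\begin{proof}
The first assertion holds because $H_1(Y,\Z)=0$. By Theorem \ref{th:main}, we have $X_\nu(F)=\emptyset$ exactly when the $\nu$-th loop $\partial D\to Y$ is not null-homotopic.

A word in the generators of $\pi_1(Y)$ effectively gives a closed edge path. Repeating vertices, we may assume that its length is at least $3$. Subdividing $\partial D$ accordingly and taking the cone from the centre of $D$, we obtain a spherical problem. An enumeration of our set would therefore enumerate the nontrivial words. The trivial words are enumerable too, so the word problem would be solvable.
\end{proof}

\section{$R$-equivalence}

Recall that $R$-equivalence on $X(K)$ is generated by the pairs $(\xi(0),\xi(\infty))$, where $\xi\colon\mathbf P^1_K\dashrightarrow X$ is a rational map defined at $0$ and $\infty$.

\begin{theorem}\label{th:R}
Let $n=3$, let $P\subset D$ be an annulus, let $Q=\emptyset$, and let $Y$ be connected. For the attached space $X$, the set $X(K)/R$ maps onto the set $[P,Y]$ of homotopy classes, that is, onto the set of conjugacy classes of $\pi_1(Y)$.
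\end{theorem}

\begin{proof}
To a $K$-point with class $(x,y)$ we assign the homotopy class of the map $f_x|_P$ of Proposition \ref{prop:necessity}. By \ref{ss:class} this is well defined.

We first prove surjectivity. Given $f\colon P\to Y$, let $(x,y)$ be the solution constructed from $f\circ\rho$ in the proof of Theorem \ref{th:main}. It is a class of a $K$-point. Suppose that the $j$-th coordinate of $f\circ\rho$ vanishes at $z\in P$. By the last assertion of Lemma \ref{lem:bump}, we have $v_w(g_j)>0$ for all generic $w\in C_*$ near $z$. So all $x_{j,i}$ are positive at $\oo_w$, and $z\in V_j$. Thus $f_x(z)$ lies in the smallest simplex containing $f(\rho(z))$. It follows that $f_x\simeq f\circ\rho\simeq f$ on $P$.

Now let $\xi$ be a rational map as above. Let $s$ be the coordinate on $\mathbf P^1$, and let $\mathcal O$ be the semilocal ring at $0$ and $\infty$. Since $H^1(\mathcal O,\operatorname{GL}_1(\HH))$ is trivial, $\xi$ has a class $(x,y)$ with entries in $\mathcal O^\times$. This is a solution over $K(s)$, and its values at $0$ and $\infty$ are classes of $\xi(0)$ and $\xi(\infty)$.

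We repeat Section \ref{sec:necessity} for $\Q(t_1,t_2,t_3,s)$, with weights $(w,\omega)\in D\times\R$. Lemma \ref{lem:parity} holds with exponents in $\Z^4$, and we obtain closed sets $U_j,V_j\subset D\times\R$. By the proof of Lemma \ref{lem:key}, a point of $U_j\cap V_j$ satisfies three independent linear equations over $\Q$. It lies on a rational line, so $w\in\Q^3$.

Choose a loop $c\colon S^1\to P$ that generates $\pi_1(P)$ and avoids the countable set $\Q^3$. The proof of Proposition \ref{prop:necessity} then gives a continuous map $S^1\times\R\to Y$. For $\omega\gg0$, uniformly in $w\in D$, the leading terms of $x$ are those of $x(0)$. At such a height $\omega$, our map and $f_{x(0)}\circ c$ have the same nonzero barycentric coordinates at each point, so they are homotopic. The same holds for $\omega\ll0$ and $x(\infty)$. Hence $\xi(0)$ and $\xi(\infty)$ have the same image in $[P,Y]$.
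\end{proof}

\end{document}
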